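\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Incidence estimates for well spaced tubes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp bound for the number of $r$-rich $\delta$-balls of a well spaced set of $\delta$-tubes in $\RR^n$, for every $n$. Guth, Solomon and Wang proved this bound for $n=2,3$ and conjectured it in general.
\end{abstract}

\maketitle

\section{Introduction}

The theorems of Szemer\'edi--Trotter \cite{ST} and Guth--Katz \cite{GK} control the number of points that lie on many lines of a given family in $\RR^2$ or $\RR^3$. Problems of Kakeya type call for similar control when the lines are thickened to tubes, and there the bounds fail unless the tubes are kept apart in some way. Guth, Solomon and Wang \cite{GSW} showed that both theorems survive thickening if the tubes are spread as evenly as possible in the space of lines. They also proposed a version of their estimate in $\RR^n$. In this paper we prove it.

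We begin with the definitions. A $\delta$-tube is the $\delta$-neighborhood of a unit segment in $B^n(0,2)$, and its axis is the line containing the segment. A $\delta$-ball is a closed ball of radius $\sqrt n\,\delta$ with center in $\delta\ZZ^n$. (The factor $\sqrt n$ only ensures that these balls cover $\RR^n$.) For a set of $\delta$-tubes $\TT$, we write $P_r(\TT)$ for the set of $\delta$-balls that meet at least $r$ of the tubes. The distance between two lines is the angle between them plus the distance between their points nearest to the origin. We call $\TT$ \emph{$W$-spaced} if the axes of any two of its tubes are at distance at least $W^{-1}$. Such a set has $\lesssim W^{2(n-1)}$ tubes. The well spaced sets of \cite{GSW} are those with $|\TT|\sim W^{2(n-1)}$. For them, \cite[Theorem 4.1]{GSW} says that when $n=2$ or $3$,
\begin{equation}\label{gsw}
|P_r(\TT)|\lesssim_\eps \delta^{-\eps}\, r^{-\frac{n+1}{n-1}}\,|\TT|^{\frac n{n-1}}
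\qquad\text{for } r>\max(\delta^{n-1-\eps/4}|\TT|,1).
\end{equation}
The restriction on $r$ asks that a rich ball meet more tubes than an average ball does. The remark following the proof of that theorem conjectures (\ref{gsw}) for all $n$.

Our main result holds in every dimension, and it allows $\TT$ to have any cardinality.

\begin{theorem}\label{main}
Let $n\ge2$, $\eps>0$ and $1\le W\le\delta^{-1}$. Let $\TT$ be a $W$-spaced set of $\delta$-tubes in $\RR^n$.
$$\text{If } r\ge\max\big(\delta^{-\eps}(\delta W^2)^{n-1},\,2\big),$$
$$\text{then } |P_r(\TT)|\lesssim_\eps\delta^{-\eps}\,r^{-\frac{n+1}{n-1}}\,W^2|\TT|.$$
\end{theorem}

Taking $|\TT|\sim W^{2(n-1)}$ gives (\ref{gsw}) for all $n$. The proof shows that both factors $\delta^{-\eps}$ can be replaced by $\exp(C_n(\log(2/\delta))^{4/5})$. If each axis is allowed to lie within $W^{-1}$ of $O(1)$ others, then $\TT$ is a union of $O(1)$ sets that are $W$-spaced, and the theorem holds once $r$ also exceeds the number of these sets.

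We know of no earlier proof of (\ref{gsw}) for any $n\ge4$. The argument of \cite{GSW} rests on an $L^2$ estimate for the high frequency part of $\sum_T\chi_T$ and on a count of pairs of tubes. Both steps lose too much when the exponent $\frac{n+1}{n-1}$ is less than 2, which happens exactly when $n\geq 4$. Their method has since been extended to other spacing conditions in the plane \cite{FGR,DW}, to complex space \cite{TZ}, and to the problem of counting rich tubes for well spaced balls in $\RR^n$ \cite{Br}.

We derive Theorem \ref{main} from an estimate of Furstenberg type.

\begin{theorem}\label{furst}
Let $n$, $\eps$, $W$ and $\TT$ be as in Theorem \ref{main}. Let $P$ be a set of $\delta$-balls such that every tube of $\TT$ meets at least $N\ge1$ balls of $P$. Then
$$|P|\gtrsim_\eps\delta^\eps\,N|\TT|\,\min\Big(1,\ (N/W^2)^{\frac{n-1}2},\ (\delta W^2)^{-(n-1)}\Big).$$
\end{theorem}

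Nothing is assumed about how the balls are arranged along each tube. If $N=\delta^{-s}$ and $|\TT|\sim W^{2(n-1)}=\delta^{-\tau}$, then the lower bound is $\delta^{\eps-\gamma}$ with
$$\gamma=\min\Big(s+\tau,\ \frac{(n+1)s+\tau}2,\ s+n-1\Big).$$
For $n=2$ this is the exponent in the Furstenberg set theorem of Ren and Wang \cite{RW}, which applies to far more general families of lines.

Since Theorem \ref{main} is linear in $|\TT|$, it also gives information about tubes that are not well spaced.

\begin{theorem}\label{kak}
Let $\TT$ be a set of $\delta$-tubes in $\RR^n$ with $\delta$-separated axes. For $T\in\TT$, let $m(T)$ be the number of tubes of $\TT$ whose axes lie within $\delta^{1/2}$ of the axis of $T$. Then for every $\eps>0$,
$$\int\Big(\sum_{T\in\TT}\chi_T\Big)^{\frac{n+1}{n-1}}\lesssim_\eps\delta^{-\eps}\sum_{T\in\TT}m(T)^{\frac2{n-1}}\,|T|.$$
\end{theorem}

The exponent here is larger than the exponent $\frac n{n-1}$ of the Kakeya maximal conjecture. The Kakeya set conjecture in $\RR^3$ was proved by Wang and Zahl \cite{WZ}, and recent manuscripts \cite{O1,O2} announce the maximal conjecture in $\RR^3$ and the local smoothing conjecture. The Kakeya maximal inequality gives decay $r^{-\frac n{n-1}}$ for rich balls, which is slower than the decay in (\ref{gsw}). We use none of these results.

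Theorems \ref{main} and \ref{furst} are sharp because of the lattice example from \cite{GK,GSW}. We recall it, since it shows what the proof has to account for. Put $d=n-1$, let $W$ be an integer, and take the $W^{2d}$ lines $y=a+tb$ in $\RR^d\times\RR$ with $a,b\in W^{-1}\ZZ^d\cap[0,1)^d$. After a fixed dilation they are the axes of an $O(W)$-spaced set. Let $1\le S\le W$, and consider the $\sim S^2$ reduced fractions $t=i/j\in[0,1)$ with $S\le j<2S$. At each such height the lines pass through $\lesssim(SW)^d$ points of $(jW)^{-1}\ZZ^d$, and each point is on $\lesssim(W/S)^d$ lines. Hence $\gtrsim(SW)^d$ of these points are $r$-rich, with $r\sim(W/S)^d$. The points at all these heights are $\gtrsim(SW)^{-1}$-separated. So if $\delta\lesssim(SW)^{-1}$, which is the same as $r\gtrsim(\delta W^2)^d$, then
$$|P_r(\TT)|\gtrsim S^{d+2}W^d\sim r^{-\frac{n+1}{n-1}}W^2|\TT|.$$
The same points, with $N\sim S^2\lesssim\delta^{-1}$, give the middle term in Theorem \ref{furst}. The other two terms come from intersecting the lines with any $N$ horizontal hyperplanes at $\delta$-separated heights.

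In this example the set of heights branches at the scales from $1$ to about $S^{-2}$, and it does not branch between $S^{-2}$ and $\delta$. We show that such gaps account for all the multiplicity beyond the average. The main tool is the fact that two points determine a line, which also underlies Drury's X-ray estimate \cite{Dr} and Bourgain's bush argument \cite{Bo}. Suppose that every tube is fully covered by $P$. Used once, this fact bounds the multiplicity by the geometric mean of the number of lines in a ball of radius $1$ and in a ball of radius $\delta$ in the space of lines. We use it many times, each time over a short range of scales. The result is a geometric mean over all radii between $\delta$ and $1$, with binomial weights, and these weights concentrate at the radius $\delta^{1/2}$. At the critical spacing $W=\delta^{-1/2}$, that is precisely where the lines become separated. The gaps in the set of heights are crossed by a cruder inequality. No Fourier analysis is needed.

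Several ingredients come from earlier work. The two-parameter family of boxes that we use is a higher dimensional version of the phase space rectangles of Cohen, Pohoata and Zakharov \cite{CPZ}. Submodular inequalities for anisotropic boxes are central to the multislicing method of B\'enard and He \cite{BH}. In the plane, Orponen--Shmerkin \cite{OS} and Cohen--Shmerkin--Wang--Zakharov \cite{CSWZ} showed that the lattice term in the Furstenberg problem disappears when the gaps are excluded. Our treatment of small $r$ modifies the one in \cite{GSW}.

\vskip5pt
{\bf Notation.} Throughout, $d=n-1$, and implicit constants depend only on $n$ unless a subscript says otherwise. For $0<\delta\le1$ we put
$$\Lambda=\Lambda(\delta)=\exp\big((\log(2/\delta))^{4/5}\big)\ge2,$$
and $X\lessapprox Y$ means $X\le\Lambda^CY$ with $C=C(n)$. From now on $|\cdot|$ is the sup norm on vectors. For $z=(a,b)\in\RR^d\times\RR^d$ we write $\pi_tz=a+tb$, and we think of $z$ as the segment $\ell_z=\{(\pi_tz,t):0\le t<1\}$.

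\section{Counting the lines through a point}

Fix integers $D\ge4$ and $J\ge1$. The implicit constants in this section do not depend on them. For an integer $j\ge0$, let $[y]_j$ be the half-open $D$-adic cube of side $D^{-j}$ containing $y\in\RR^d$. For $t\in[0,1)$, let $t_j=D^{-j}\lfloor D^jt\rfloor$.

A nonempty set $Y\subset D^{-J}\ZZ\cap[0,1)$ has \emph{branching numbers} $N_1,\dots,N_J$ if, for each $j$, every $D$-adic interval of length $D^{-(j-1)}$ that meets $Y$ has exactly $N_j$ children that meet $Y$. In that case $|Y|=N_1\cdots N_J$.

We write $H$ for Shannon entropy, with logarithms to base $D$. Besides the chain rule and the bound by the logarithm of the number of values, we use that conditioning does not increase entropy, and the consequence
\begin{equation}\label{triangle}
H(z\mid A)\le H(z\mid A')+H(A'\mid A).
\end{equation}

\begin{prop}\label{key}
Let $\lambda\ge0$, and let $Z\subset[0,1)^{2d}$ be nonempty and $D^{-\lambda}$-separated. For each $z\in Z$ let $Y(z)$ be a set with branching numbers $N_1,\dots,N_J$, the same for all $z$. Let $h$ be the number of $j$ with $N_j\ge4$. Choose $z\in Z$ uniformly at random, and then $t\in Y(z)$ uniformly at random. Then
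$$H\big(z\mid t,[\pi_tz]_J\big)\le d\max\Big(0,\ \lambda-\frac h2,\ 2\lambda-J\Big)+O(J^{2/3}).$$
\end{prop}

In the application, $D^{-J}$ is about $\delta$, $D^\lambda=W$, and $D^h$ is at least about $N$. The left side is the logarithm of the number of lines through a typical marked point, and the three terms on the right correspond to the three terms in Theorem \ref{furst}. The base $D$ will be small enough that $D^{J^{2/3}}\lessapprox1$.

To prove the proposition we interpolate between a point and a ball of lines. For integers $v\ge0$ and $0\le w\le J$, define
$$\omega(v,w)=\big(t_w,\ [b]_v,\ [\pi_{t_w}z]_{v+w}\big),\qquad M(v,w)=H\big(z\mid\omega(v,w)\big).$$
So $\omega(v,w)$ records a box of length $D^{-w}$ and width $D^{-v-w}$ around the point $(\pi_tz,t)$, through which $\ell_z$ passes lengthwise. The quantity that we want to bound is $M(0,J)$. At the other extreme, $\omega(v,0)$ records the cube of side $D^{-v}$ that contains $z$, so the separation of $Z$ gives
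\begin{equation}\label{initial}
M(v,0)\le2d(\lambda-v)_++O(1).
\end{equation}
We need two ways to decrease $w$. The first is available at every scale.

\begin{lemma}\label{gap}
Let $0\le u\le k$ be integers with $w+k\le J$. Then
\begin{equation}\label{move}
H\big(\omega(v+u,w)\mid\omega(v,w+k),[b]_{v+u}\big)=O(1),
\end{equation}
and
\begin{equation}\label{gapineq}
M(v,w+k)\le M(v+u,w)+du+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Fix the values of $\omega(v,w+k)$ and $[b]_{v+u}$. They determine $t_{w+k}$ and $t_w$, and $0\le t_{w+k}-t_w<D^{-w}$. In the identity
$$\pi_{t_w}z=\pi_{t_{w+k}}z-(t_{w+k}-t_w)b,$$
the first term is confined to a cube of side $D^{-v-w-k}$, and the second to a cube of side $D^{-v-w-u}$. So $[\pi_{t_w}z]_{v+u+w}$ takes at most $3^d$ values, which proves (\ref{move}).

Given $\omega(v,w+k)$, the cube $[b]_{v+u}$ takes at most $D^{du}$ values. Hence $H(\omega(v+u,w)\mid\omega(v,w+k))\le du+O(1)$, and (\ref{gapineq}) follows from (\ref{triangle}).
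\end{proof}

The second is available when the sets $Y(z)$ branch at the first level of the step.

\begin{lemma}\label{twopoints}
If $k\ge1$, $w+k\le J$ and $N_{w+1}\ge4$, then
$$M(v,w+k)\le\tfrac12M(v,w)+\tfrac12M(v+k,w)+O(1).$$
\end{lemma}

\begin{proof}
We first choose a second point on the line. List from left to right the children $I_1,\dots,I_{N_{w+1}}$ of $[t_w,t_w+D^{-w})$ that meet $Y(z)$. If $t\in I_i$, choose $t'$ uniformly in $Y(z)\cap I_{i+2}$, with the index taken modulo $N_{w+1}$. All these children contain equally many points of $Y(z)$, so $(z,t')$ has the same law as $(z,t)$. Also $t'_w=t_w$. Since $N_{w+1}\ge4$, a whole child lies between $I_i$ and $I_{i+2}$, and therefore
\begin{equation}\label{apart}
|t_{w+k}-t'_{w+k}|\ge D^{-w-1}.
\end{equation}

Let $\Omega=\omega(v,w)$ and $X=\omega(v,w+k)$, and let $X'$ be defined like $X$ with $t'$ in place of $t$. The pairs $(\Omega,X)$ and $(\Omega,X')$ have the same law. Put $\sigma=\log_D(N_{w+1}\cdots N_{w+k})$. We estimate $H(z,X,X'\mid\Omega)$ from both sides.

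\vskip5pt
{\bf The lower bound.} The pairs $(z,\Omega)$ and $(z,t_w)$ determine each other. Given this pair, $X$ is equivalent to $t_{w+k}$, which is uniform among $D^\sigma$ values. Given $X$ as well, $X'$ is uniform among $D^\sigma/N_{w+1}\ge D^{\sigma-1}$ values. By the chain rule,
\begin{equation}\label{lower}
H(z,X\mid\Omega)=M(v,w)+\sigma,\qquad H(z,X,X'\mid\Omega)\ge M(v,w)+2\sigma-1.
\end{equation}

\vskip5pt
{\bf The upper bound.} By the chain rule again,
\begin{equation}\label{upper}
H(z,X,X'\mid\Omega)\le2H(X\mid\Omega)+H(z\mid X,X').
\end{equation}
The case $u=0$ of (\ref{move}) says that $H(\Omega\mid X)=O(1)$. Thus $H(z\mid X,\Omega)\ge M(v,w+k)-O(1)$ by (\ref{triangle}). Together with the first part of (\ref{lower}), this gives
\begin{equation}\label{onepoint}
H(X\mid\Omega)=H(z,X\mid\Omega)-H(z\mid X,\Omega)\le M(v,w)+\sigma-M(v,w+k)+O(1).
\end{equation}

The pair $(X,X')$ records $s=t_{w+k}$ and $s'=t'_{w+k}$, and it records $\pi_sz$ and $\pi_{s'}z$ to within $D^{-v-w-k}$. By (\ref{apart}), it confines $b=(\pi_sz-\pi_{s'}z)/(s-s')$ to a cube of side $2D^{1-v-k}$. Hence
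$$H([b]_{v+k}\mid X,X')\le d\log_D(2D+1)=O(1).$$
Now (\ref{move}) with $u=k$ gives $H(\omega(v+k,w)\mid X,X')=O(1)$, and so by (\ref{triangle}),
\begin{equation}\label{pair}
H(z\mid X,X')\le M(v+k,w)+O(1).
\end{equation}

Substituting (\ref{onepoint}) and (\ref{pair}) into (\ref{upper}) and comparing with (\ref{lower}), we obtain
$$M(v,w)+2\sigma\le2M(v,w)+2\sigma-2M(v,w+k)+M(v+k,w)+O(1).$$
The terms $2\sigma$ cancel, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $k=\lceil J^{1/3}\rceil$. We cut $(0,J]$ into intervals $(w_i,w_{i+1}]$, starting from $w_0=0$. Suppose $w_i<J$ has been chosen.
\begin{itemize}
\item If $N_{w_i+1}\ge4$, put $w_{i+1}=\min(w_i+k,J)$, and call the interval a \emph{block}.
\item Otherwise let $w_{i+1}$ be the largest $w\le J$ such that $N_{w_i+1},\dots,N_w$ are all less than 4, and call the interval a \emph{gap}.
\end{itemize}
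Write $k_i=w_{i+1}-w_i$. All blocks except possibly the last have length $k$, and no two gaps are adjacent. So there are $O(J^{2/3})$ intervals. Each $j$ with $N_j\ge4$ lies in a block, so the total length $h'$ of the blocks is at least $h$.

Fix an integer $u$ with $0\le u\le J-h'$. Write $u=\sum u_i$, where the $u_i$ are integers, $0\le u_i\le k_i$ for gaps, and $u_i=0$ for blocks. Define independent random variables $V_i$ as follows. For a gap, $V_i=u_i$. For a block, $V_i$ is $0$ or $k_i$, each with probability $\frac12$. Lemmas \ref{gap} and \ref{twopoints} say that for every $i$ and every integer $v\ge0$,
$$M(v,w_{i+1})\le\EE\,M(v+V_i,w_i)+du_i+O(1).$$
We start from $M(0,J)$ and apply these inequalities in turn, from the last interval to the first. With $V=\sum V_i$, the result is
$$M(0,J)\le\EE\,M(V,0)+du+O(J^{2/3}).$$
The mean of $V$ is $u+h'/2$, and its variance is at most $kJ/4$. So $\EE|V-\EE V|\lesssim J^{2/3}$, and (\ref{initial}) gives
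$$M(0,J)\le2d\Big(\lambda-\frac{h'}2-u\Big)_++du+O(J^{2/3}).$$

It remains to choose $u$. Apart from the error term, the right side is then bounded as follows.
\begin{itemize}
\item If $\lambda\le h'/2$, take $u=0$. The bound is $0$.
\item If $h'/2<\lambda\le J-h'/2$, take $u=\lceil\lambda-h'/2\rceil\le J-h'$. The bound is $d(\lambda-h/2)+d$.
\item If $\lambda>J-h'/2$, take $u=J-h'$. The bound is $d(2\lambda-J)$.
\end{itemize}
This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{furst}}

It is convenient to work with dyadic cubes. For dyadic $\delta\le1$, let $\cQ_\delta$ be the set of half-open dyadic cubes of side $\delta$ in $\RR^d\times[0,1)$. We say that $z\in[0,1)^{2d}$ is \emph{incident} to $q\in\cQ_\delta$ if $\ell_z$ meets $3q$, the concentric cube of side $3\delta$. The following facts are immediate from $|b|<1$ and the definition.
\begin{enumerate}
\item[(I1)] Each $z$ is incident to $\lesssim\delta^{-1}$ cubes of $\cQ_\delta$.
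\item[(I2)] If $z$ is incident to $q$, then it is incident to every dyadic cube of side at most 1 containing $q$.
\item[(I3)] If $z$ is incident to $q\in\cQ_\delta$ and $(y,t)\in q$, then $|\pi_tz-y|\le4\delta$.
\end{enumerate}

In these terms, the estimate that we want is the following.

\begin{prop}\label{modelfurst}
Let $W\ge1$, and let $Z\subset[0,1)^{2d}$ be $W^{-1}$-separated. Suppose that $P\subset\cQ_\delta$ and that each $z\in Z$ is incident to at least $N\ge1$ cubes of $P$. Then
$$N|Z|\lessapprox\mu|P|,\qquad\text{where }\mu=\max\big(1,\ (W^2/N)^{d/2},\ (\delta W^2)^d\big).$$
\end{prop}

\begin{proof}
We may assume that $Z$ is nonempty. If $\delta\gtrsim1$, then $N|Z|\lesssim W^{2d}\lesssim\mu$, so we may also assume that $\delta$ is small. Put
$$L=\log_2(1/\delta),\qquad\kappa=\lceil L^{1/4}\rceil,\qquad D=2^\kappa,\qquad J=\lceil L/\kappa\rceil.$$
Then $\delta/D<D^{-J}\le\delta$. Since $J\sim L^{3/4}$ and $\kappa J^{2/3}\sim L^{3/4}$, we have
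\begin{equation}\label{losses}
(2\kappa+2)^J\lessapprox1,\qquad D\le D^{J^{2/3}}\lessapprox1.
\end{equation}

Let $Y_0(z)$ be the set of heights of the bottom faces of the cubes of $P$ incident to $z$. This is a subset of $D^{-J}\ZZ\cap[0,1)$. By (I3), we have $|Y_0(z)|\gtrsim N$, and the pairs $(t,[\pi_tz]_J)$ with $z\in Z$ and $t\in Y_0(z)$ take $\lesssim D^d|P|$ values in all.

Next we prune $Y_0(z)$ by a standard procedure (see for instance \cite{KS}). For $j=J,J-1,\dots,1$ in turn, sort the occupied intervals of length $D^{-(j-1)}$ into $\kappa+1$ classes, according to the range $[2^i,2^{i+1})$ that contains their number of occupied children. Keep the class containing the most points, and keep exactly $2^i$ occupied children of each interval in it. By the earlier steps, all occupied children contain equally many points. So this step keeps at least a fraction $1/(2\kappa+2)$ of the points, and it does not change the branching at finer levels. We end with a set $Y(z)\subset Y_0(z)$ whose branching numbers are powers of 2.

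There are at most $(\kappa+1)^J$ possible sequences of branching numbers. Let $Z'$ be the set of $z$ with the most common sequence $N_1,\dots,N_J$. By (\ref{losses}),
$$|Z'|\gtrapprox|Z|,\qquad N_1\cdots N_J\gtrapprox N.$$
If $h$ is the number of $j$ with $N_j\ge4$, then $N_1\cdots N_J\le2^JD^h$, and so $D^h\gtrapprox N$.

Apply Proposition \ref{key} to $Z'$, with $D^\lambda=W$, and write $x=(t,[\pi_tz]_J)$. Using (\ref{losses}) again, we get
$$D^{H(z\mid x)}\lessapprox\max\big(1,\ (W^2D^{-h})^{d/2},\ (W^2D^{-J})^d\big)\lessapprox\mu.$$
The pairs $(z,t)$ and $(z,x)$ determine each other. Therefore
$$N|Z|\lessapprox|Z'|N_1\cdots N_J=D^{H(z,t)}=D^{H(x)}D^{H(z\mid x)}\lessapprox\mu|P|.\qedhere$$
\end{proof}

The next lemma passes from tubes and balls to this setting. It will be used again in the next section.

\begin{lemma}\label{coords}
Let $\delta$ be sufficiently small, and let $\TT$ be a $W$-spaced set of $\delta$-tubes. There are subsets $\TT_1,\dots,\TT_{2n-1}$, with each tube belonging to at least $n$ of them, and a dyadic $\delta'$ with $\delta\le\delta'\lesssim\delta$, such that the following holds for each $i$. We can assign a point $z(T)\in[0,1)^{2d}$ to each $T\in\TT_i$, and a cube $q(\beta)\in\cQ_{\delta'}$ to each $\delta$-ball $\beta$ meeting a tube of $\TT$, so that
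\begin{enumerate}
\item $|z(T)-z(T')|\gtrsim W^{-1}$ whenever $T\ne T'$;
\item each cube is assigned to $O(1)$ balls;
\item if $T$ meets $\beta$, then $z(T)$ is incident to $q(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix unit vectors $e_1,\dots,e_{2n-1}$, any $n$ of which are linearly independent. By compactness there is $c>0$ such that every unit vector $e$ has $|e\cdot e_i|<c$ for at most $n-1$ values of $i$. Let $\TT_i$ consist of the tubes whose direction $e$ has $|e\cdot e_i|\ge c$.

Rotate so that $e_i$ is the last coordinate vector. The axes of the tubes of $\TT_i$ become graphs $y=a'+sb'$ with $|a'|,|b'|\lesssim1$, and the distance between two axes is at most a constant times the distance between their parameters $(a',b')$. Let $\mathbf 1=(1,\dots,1)$, and apply the affine map
$$(y,s)\mapsto\Big(\eta y+\frac{1+t}2\mathbf 1,\ t\Big),\qquad t=\frac{s+4}8.$$
Each axis becomes a graph $y=a+tb$, with $a=\frac12\mathbf 1+\eta(a'-4b')$ and $b=\frac12\mathbf 1+8\eta b'$. For a small constant $\eta$, the point $z(T)=(a,b)$ lies in $[0,1)^{2d}$, and (1) holds.

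The tubes and the balls meeting them lie in $B^n(0,3)$, whose image lies in $\RR^d\times[0,1)$. Let $q(\beta)$ be the cube containing the image of the center of $\beta$. If $T$ meets $\beta$, this image is within $C\delta$ of $\ell_{z(T)}$. So (2) and (3) hold for the smallest dyadic $\delta'\ge C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{furst}]
The theorem is trivial if $\delta\gtrsim1$, since then $N|\TT|\lesssim1$. Otherwise, one of the sets $\TT_i$ in Lemma \ref{coords} contains at least half of $\TT$. The corresponding points $z(T)$ are $(CW)^{-1}$-separated, and each is incident to $\gtrsim N$ of the cubes $q(\beta)$ with $\beta\in P$. The theorem now follows from Proposition \ref{modelfurst}, because $\Lambda^C\lesssim_\eps\delta^{-\eps}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

For $Z\subset[0,1)^{2d}$, let $P_r(Z,\delta)$ be the set of cubes of $\cQ_\delta$ incident to at least $r$ points of $Z$. Note that $\frac{n+1}{n-1}=1+\frac2d$.

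\begin{prop}\label{modelmain}
There is a constant $C_0=C_0(n)$ with the following property. Let $W\ge1$, let $\delta\le1$ be dyadic, and let $Z\subset[0,1)^{2d}$ be $W^{-1}$-separated. If $r\ge\max(\Lambda^{C_0}(\delta W^2)^d,2)$, then
$$|P_r(Z,\delta)|\lessapprox r^{-1-\frac2d}\,W^2|Z|.$$
\end{prop}

We first check that this implies Theorem \ref{main}. We may assume that $\delta$ is small in terms of $n$ and $\eps$, since otherwise $|\TT|$ and $|P_1(\TT)|$ are $O_\eps(1)$. Suppose that a $\delta$-ball meets at least $r\ge2$ tubes. Each of these tubes lies in at least $n$ of the $2n-1$ sets in Lemma \ref{coords}, so some $\TT_i$ contains more than $r/2$ of them. In particular it contains at least $r'=\max(r/2,2)$ of them. With $Z_i=\{z(T):T\in\TT_i\}$, it follows that
$$|P_r(\TT)|\lesssim\sum_i|P_{r'}(Z_i,\delta')|.$$
Each $Z_i$ is $(CW)^{-1}$-separated. Since $\delta$ is small, the hypothesis on $r$ gives $r'\ge\Lambda(\delta')^{C_0}(\delta'(CW)^2)^d$. So Proposition \ref{modelmain} applies to each term, and the theorem follows.

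The proof of the proposition has two cases. Large $r$ is handled by Proposition \ref{modelfurst}, and small $r$ is then reduced to large $r$ at coarser scales.

\subsection{The case $r\ge\Lambda^{C_0}$}\label{large}

Let $P=P_r(Z,\delta)$, which we may assume is nonempty. There are at least $r|P|$ incidences between $Z$ and $P$. By (I1) and dyadic pigeonholing, there are $N\ge1$ and $Z'\subset Z$ such that each $z\in Z'$ is incident to between $N$ and $2N$ cubes of $P$, and
\begin{equation}\label{pigeon}
r|P|\lessapprox N|Z'|.
\end{equation}
Applying Proposition \ref{modelfurst} to $Z'$ and cancelling $|P|$, we find that
$$r\le\Lambda^{C_1}\max\big(1,\ (W^2/N)^{d/2},\ (\delta W^2)^d\big),$$
where $C_1=C_1(n)\geq 0$ does not depend on $C_0$. We set $C_0=C_1+1$. Since $r\ge\Lambda^{C_0}\max(1,(\delta W^2)^d)$, the maximum must be attained by the middle term. Hence $N\lessapprox W^2r^{-2/d}$, and (\ref{pigeon}) gives the required bound.

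\subsection{The case $2\le r<\Lambda^{C_0}$}

In this range it is enough to prove that
\begin{equation}\label{tworich}
|P_2(Z,\delta)|\lessapprox W^2|Z|.
\end{equation}
We start with transverse intersections. Let $P^{\rm tr}(Z,\delta)$ be the set of cubes of $\cQ_\delta$ incident to two points $(a,b),(a',b')\in Z$ with $|b-b'|\ge1/8$.

\begin{lemma}\label{transverse}
If $W\ge1$, $\delta\le1$ is dyadic, and $Z\subset[0,1)^{2d}$ is $W^{-1}$-separated, then $|P^{\rm tr}(Z,\delta)|\lessapprox W^2|Z|$.
\end{lemma}

\begin{proof}
Let $\rho_0$ be the dyadic number with $W^{-2}/2<\rho_0\le W^{-2}$. If $\delta\ge\rho_0$, the bound follows from (I1). So suppose that $\delta<\rho_0$, and put $R=\Lambda(\delta)^{C_0}$. For dyadic $\rho\in[\delta,\rho_0]$ we have $\Lambda(\rho)\le\Lambda(\delta)$ and $\rho W^2\le1$. The case proved in \S\ref{large} therefore gives
\begin{equation}\label{allscales}
|P_R(Z,\rho)|\lessapprox W^2|Z|.
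\end{equation}
In particular, we only need to count the cubes $q\in P^{\rm tr}(Z,\delta)$ that are incident to fewer than $R$ points of $Z$.

For each such $q$, let $Q$ be the largest dyadic cube containing $q$ that has side at most $\rho_0$ and is incident to fewer than $R$ points of $Z$. If $Q$ has side $\rho_0$, then it belongs to $P_1(Z,\rho_0)$ by (I2), and there are $\lesssim W^2|Z|$ such cubes by (I1). Otherwise the parent of $Q$ belongs to $P_R(Z,\rho)$ for some dyadic $\rho\in[\delta,\rho_0]$. Summing (\ref{allscales}) over $\rho$, we see that there are $\lessapprox W^2|Z|$ cubes $Q$ altogether.

Now fix $Q$. By (I2), any pair $z,z'$ incident to a cube $q\subset Q$ is also incident to $Q$, so there are fewer than $R^2$ such pairs. If both points are incident to $q$ and $(y,t)\in q$, then $|\pi_t(z-z')|\le8\delta$ by (I3). When $|b-b'|\ge1/8$, this confines $t$ to an interval of length $O(\delta)$, and so the pair accounts for $O(1)$ cubes $q$. Thus $Q$ contains $\lesssim R^2\lessapprox1$ cubes of $P^{\rm tr}(Z,\delta)$.
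\end{proof}

To deduce (\ref{tworich}), we rescale according to the angle, as in \cite{GSW}. By (I1) we may assume that $\delta\le W^{-2}/100$. Let $q\in P_2(Z,\delta)$ be incident to distinct points $z=(a,b)$ and $z'=(a',b')$ of $Z$, and pick $(y,t)\in q$. Choose a dyadic $\theta$ with $\theta/2<|z-z'|\le\theta$, so that $W^{-1}\le\theta\le1$. By (I3) we have $|a-a'|\le|b-b'|+8\delta$, and hence
$$|b-b'|\ge|z-z'|-8\delta\ge\theta/4.$$

Both $z$ and $z'$ lie in a cube $U=z_0+[0,2\theta)^{2d}$ with $z_0\in\theta\ZZ^{2d}\cap[0,1)^{2d}$. For fixed $\theta$, these cubes have bounded overlap. The set
$$Z_U=\frac{(Z\cap U)-z_0}{2\theta}\subset[0,1)^{2d}$$
is $(2\theta W)^{-1}$-separated, and the corresponding map on $\RR^d\times[0,1)$ is
$$A_U(y,t)=\Big(\frac{y-\pi_tz_0}{2\theta},\ t\Big).$$
Put $\tilde\delta=2\delta/\theta$, a dyadic number in $[\delta,1]$. By (I3), the point $A_U(y,t)$ is within $\tilde\delta$ of both rescaled lines, and their slopes differ by at least $1/8$. So the cube $\tilde q\in\cQ_{\tilde\delta}$ containing this point belongs to $P^{\rm tr}(Z_U,\tilde\delta)$.

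The set $A_U^{-1}(\tilde q)$ is a sheared box of height $\tilde\delta$, width $4\delta$ and bounded slope. It meets $\lesssim\theta^{-1}$ cubes of $\cQ_\delta$, one of which is $q$. By Lemma \ref{transverse}, and because $\Lambda(\tilde\delta)\le\Lambda(\delta)$,
$$|P_2(Z,\delta)|\lesssim\sum_\theta\sum_U\theta^{-1}|P^{\rm tr}(Z_U,\tilde\delta)|\lessapprox\sum_\theta\sum_U\theta^{-1}(\theta W)^2|Z\cap U|\lesssim W^2|Z|.$$
This proves (\ref{tworich}), and with it Proposition \ref{modelmain} and Theorem \ref{main}. \qed

\vskip5pt
Remark. The small $r$ argument in \cite{GSW} goes directly from scale $\delta$ to scale $W^{-2}$ and counts pairs of tubes in each ball of that size. This is affordable only if $\frac{n+1}{n-1}\ge2$. In Lemma \ref{transverse} we stop just before the cube becomes $R$-rich, so there are never more than $R^2$ pairs to count.

\section{An application to the Kakeya problem}

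In this section we prove Theorem \ref{kak}. Write $p=\frac{n+1}{n-1}$. The first step is the case in which the axes are $\delta^{1/2}$-separated.

\begin{lemma}\label{critical}
If $\TT$ is a $\delta^{-1/2}$-spaced set of $\delta$-tubes, then
$$\int\Big(\sum_{T\in\TT}\chi_T\Big)^p\lesssim_\eps\delta^{-\eps}\delta^{n-1}|\TT|.$$
\end{lemma}

\begin{proof}
The set where $\sum_T\chi_T\ge r$ is covered by the balls of $P_r(\TT)$. So the integral is $\lesssim\sum_rr^p\delta^n|P_r(\TT)|$, where $r$ runs over the $O(\log(2/\delta))$ dyadic numbers between $1$ and $|\TT|$. For $r\ge\max(\delta^{-\eps/4},2)$, Theorem \ref{main} with $W=\delta^{-1/2}$ gives $r^p|P_r(\TT)|\lesssim_\eps\delta^{-1-\eps/4}|\TT|$. For smaller $r$ we use $|P_1(\TT)|\lesssim\delta^{-1}|\TT|$ and $r^p\lesssim\delta^{-3\eps/4}$. Summing over $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kak}]
For dyadic $m\ge1$, let $\TT_m$ be the set of tubes with $m/2<m(T)\le m$. Since the axes are $\delta$-separated, only $O(\log(2/\delta))$ of these sets are nonempty.

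Join two tubes of $\TT_m$ if their axes are within $\delta^{1/2}$ of each other. Every vertex of this graph has degree less than $m$. A greedy coloring therefore splits $\TT_m$ into sets $\TT_{m,1},\dots,\TT_{m,m}$, each of which is $\delta^{-1/2}$-spaced. By convexity and Lemma \ref{critical},
$$\int\Big(\sum_{T\in\TT_m}\chi_T\Big)^p\le m^{p-1}\sum_{i=1}^m\int\Big(\sum_{T\in\TT_{m,i}}\chi_T\Big)^p\lesssim_\eps\delta^{-\eps/2}m^{p-1}\delta^{n-1}|\TT_m|.$$
Since $p-1=\frac2{n-1}$ and $|T|\sim\delta^{n-1}$, summing over $m$ gives the theorem.
\end{proof}

Remark. By H\"older's inequality and Lemma \ref{critical}, any set of $\delta$-tubes in $\RR^n$ with $\delta^{1/2}$-separated axes satisfies $|\bigcup T|\gtrsim_\eps\delta^\eps\sum|T|$. The exponent $p$ in Theorem \ref{kak} cannot be increased. Indeed, in the lattice example with $S=1$ and $\delta=W^{-2}$, we have $m(T)\lesssim1$ and $\sum|T|\sim1$, while $\int(\sum\chi_T)^{p'}\gtrsim W^{d(p'-p)}$ for every $p'>p$.

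\end{document}
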